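\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}

\title[Light open mappings]{The sharp smoothness for the sign of the Jacobian of light open mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how smooth a light open mapping of $\RR^n$ must be in order to behave like a tame one. If its derivative is H\"older continuous with exponent $1/2$, then its Jacobian does not change sign and its fibres are discrete. For every $n\ge3$ and $\alpha<1/2$, both conclusions fail for some light open mapping of class $C^{1,\alpha}$. In particular, Whyburn's conjecture on mappings of the $3$-ball holds in the class $C^{1,\alpha}$ if and only if $\alpha\ge1/2$.
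\end{abstract}

\section{Introduction.}

An inverse mapping theorem deduces topological properties of a mapping from its Jacobi matrices. F.~H.~Clarke \cite{Cl} proved such a theorem for Lipschitz mappings. T.~Fukui, K.~Kurdyka and L.~Paunescu \cite{FKP} proved several for \textbf{tame} mappings, that is, subanalytic mappings or mappings definable in an o-minimal structure. The most basic condition in this subject is that the Jacobian does not change sign. For tame mappings its meaning is known exactly: a continuous definable mapping of a domain of $\RR^n$ into $\RR^n$ is open if and only if its fibres are finite and its Jacobian does not change sign \cite{GR,DP}.

Without tameness, the natural hypothesis is that the mapping is open and \textbf{light}, which means that its fibres are totally disconnected. In the plane such mappings have discrete fibres and a constant orientation, by Sto\"{\i}low's theorem. Whyburn conjectured that a light open self-mapping of a ball which is a homeomorphism on the boundary and preserves the interior is a homeomorphism. D.~Wilson \cite{Wi} disproved this with a continuous mapping; see also Walsh \cite{Wa}. On the other hand, P.~T.~Church \cite{Ch} showed that light open mappings of class $C^n$ are discrete, and the conjecture was verified for some differentiable mappings in \cite{CM}. To our knowledge, it was not known whether a counterexample can be of class $C^1$.

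In this paper we show that it can, and we find the exact threshold. It is $C^{1,1/2}$, in every dimension $n\ge3$.

Section \ref{S:Prel} collects the topological tools. In Section \ref{S:Res} we state Theorems \ref{THM1} and \ref{THM2}. Section \ref{S:Key} contains the key lemma, which makes a sphere critical with nearly optimal smoothness. We prove Theorem \ref{THM1} in Section \ref{S:Pf1} and Theorem \ref{THM2}, which is the main work, in Section \ref{S:Pf2}. In Section \ref{S:Rem} we comment on the exponent.

Several ideas have predecessors. The reduction to planar slices in Section \ref{S:Pf1} is Church's method. Gaining smoothness by composing with a snowflaking homeomorphism is an idea of Bonk and Heinonen \cite{BH}; see also \cite{KTW}. Interlacing sheets by branching is familiar from the work of Rickman \cite{Ri} and of Heinonen and Rickman \cite{HR}.

\section{Preliminaries}\label{S:Prel}

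\subsection{Light and open mappings}
We write $\dim$ for topological dimension and $\cH^s$ for Hausdorff measure. A mapping is \textbf{discrete} if its fibres are discrete. We use the following classical facts.

\begin{lem}\label{classical}
\begin{enumerate}
\item If $\cH^{k+1}(A)=0$, then $\dim A\le k$. If $f$ is continuous and light on a compact set $A$, then $\dim A\le\dim f(A)$. A relatively closed set of dimension at most $n-2$ does not disconnect a domain of $\RR^n$ \cite{HW}.
\item A continuous light open mapping of a plane domain into $\RR^2$ is discrete \cite{St}.
\item A continuous discrete open mapping of a domain of $\RR^n$ into $\RR^n$ is a local homeomorphism outside a closed set of dimension at most $n-2$ (\v Cernavski\u\i\ and V\"ais\"al\"a, see \cite{Va}).
\item Two finite families of disjoint smooth embeddings of the closed ball into a connected oriented manifold without boundary, with corresponding orientations equal, differ by a compactly supported diffeomorphism \cite[Chapter 8]{Hi}.
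\end{enumerate}
\end{lem}

\subsection{Spread manifolds}\label{spread}
A \textbf{spread manifold} is a smooth $3$-manifold $X$ with a continuous mapping $\pi:X\to\RR^3$ which has, in suitable local coordinates, one of three forms:
\begin{itemize}
\item the identity, at a \textbf{regular} point;
\item $(w,s)\mapsto(w^2,s)$ with $w\in\mathbf{C}$, at a \textbf{branch} point;
\item $(x,s)\mapsto(x,|s|)$ with $x\in\RR^2$, at a \textbf{fold} point.
\end{itemize}
Away from the folds and the boundary, $\pi$ is open and discrete. A segment can be lifted until the lift meets a fold or the boundary. We denote by $d(x,x')$ the infimum of the lengths of $\pi\circ\beta$, over paths $\beta$ from $x$ to $x'$.

For a closed ball $I\subset\RR^3$, the \textbf{pillow} $\Pi(I)=I^+\cup I^-$ consists of two copies of $I$ glued along the boundary, smoothed by the radial coordinate. It is a $3$-sphere with a fold along $\partial I$.

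Let $\Delta\subset X$ and $\Delta'\subset X'$ be smooth discs of regular points which $\pi$ maps diffeomorphically onto the same disc. To \textbf{cross-glue} is to cut along both discs and join each side of $\Delta$ to the opposite side of $\Delta'$. The edge of the disc becomes a branch curve, where we use the square root of the Euclidean normal coordinate. The operation commutes with homotheties of $\RR^3$.

For interior discs the result is the connected sum $X\#X'$. So if $X'$ is a pillow, there is a diffeomorphism of $X$ onto the result which is the identity outside any prescribed ball neighbourhood of $\Delta$. We also cross-glue along half-discs which meet $\partial X$ and $\partial X'$ transversally in an arc, near which the two boundaries have the same image. The result is then a boundary connected sum.

\subsection{Notations}
Norms are Euclidean, $B(y,r)$ is a closed ball, and $df$, $d^2f$ are the first two derivatives. ``Smooth'' means $C^\infty$. A mapping is of class $C^{1,\alpha}$ if its derivative is locally H\"older continuous with exponent $\alpha$. The letter $K$ denotes constants which may change from line to line.

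\section{Results and Examples}\label{S:Res}

We first recall the theorem which we sharpen.

\begin{thm}[Church]
A light open mapping $\RR^n\to\RR^n$ of class $C^n$ is discrete.
\end{thm}

Our first result lowers the smoothness to a level independent of $n$.

\begin{thm}\label{THM1}
Let $U\subset\RR^n$ be a domain, $n\ge3$, and let $f:U\to\RR^n$ be light, open and of class $C^{1,1/2}$. Then $\det df$ does not change sign and $f$ is discrete. Hence $f$ is locally invertible outside a closed set of dimension at most $n-2$.
\end{thm}

The next theorem shows that the exponent is exact.

\begin{thm}\label{THM2}
Let $0<\alpha<1/2$ and $n\ge3$. There is a light open mapping $f:\RR^n\to\RR^n$ of class $C^{1,\alpha}$ which has a non-discrete fibre and whose Jacobian takes both signs. For $n=3$, it can be chosen to be the identity outside a ball and to map that ball into itself.
\end{thm}

\begin{cor}\label{COR}
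Let $B$ be the closed unit ball of $\RR^3$ and $0<\alpha\le1$. Consider the continuous light open mappings $f:B\to B$ which are of class $C^{1,\alpha}$ in $\Int B$, satisfy $f^{-1}(\partial B)=\partial B$, and are homeomorphisms on $\partial B$. All of them are homeomorphisms if and only if $\alpha\ge1/2$.
\end{cor}

\begin{exam}
The fold $(x_1^2,x_2,\dots,x_n)$ is smooth and light, and its Jacobian changes sign. So openness is needed in Theorem \ref{THM1}. The mapping $(w,x)\mapsto(w^2,x)$ of $\mathbf{C}\times\RR^{n-2}$ satisfies all the hypotheses. So the dimension $n-2$ cannot be lowered.
\end{exam}

The mapping of Theorem \ref{THM2} is built from folds. Near each fold we attach smaller pillows which cover both sides of its image, and we treat their folds in the same way. The difficulty is to make this process reproduce itself exactly.

\section{Flattening key lemma}\label{S:Key}

\begin{lem}\label{key}
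Let $2/3<\gamma<1$ and $\delta>0$. There is a homeomorphism $\Theta$ of $S^2\times\RR$, of class $C^1$, with the following properties. It is the identity for $|s|\ge\delta$. Its derivative vanishes on $\Theta^{-1}(S^2\times0)$, and elsewhere it is a smooth local diffeomorphism. At a point whose image has height $0<|s|\le1$,
\begin{equation}\label{theta}
\|d\Theta\|\le K|s|^{1-\gamma},\qquad \|d^2\Theta\|\le K|s|^{1-2\gamma},\qquad \|(d\Theta)^{-1}\|\le K|s|^{-2/5}.
\end{equation}
\end{lem}

\begin{proof}
\emph{A periodic model.} Let $q$ be a large integer. In the cylinder $(\RR/\ZZ)\times(-1,1)$ draw a smooth closed serpentine going once around, with $2q$ vertical legs of length $1$. Its length is comparable to $q$, and it has a tubular neighbourhood of width comparable to $1/q$ with normal coordinates of bounded distortion. Rescale these coordinates to map the tube onto the strip $|s|\le q^{-2}$. The singular values of this mapping are comparable to $1/q$, with absolute constants. By isotopy extension it extends to a diffeomorphism $Z$ of $(\RR/\ZZ)\times\RR$ which is the identity for $|s|\ge1$ and is isotopic to the identity through such diffeomorphisms.

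On $\RR^3$, with coordinates $(x_1,x_2,s)$, put $W=Z_2\circ V\circ Z_1$, where
\begin{itemize}
\item $Z_1$ is $Z$ acting on $(x_1,s)$;
\item $V$ is a diffeomorphism of the $s$-axis, equal to $qs$ for $|s|\le q^{-2}$ and to $s$ for $|s|\ge1$;
\item $Z_2$ is $q^{-1}Z(q\,\cdot)$ acting on $(x_2,s)$.
\end{itemize}
On the preimage under $W$ of the slab $|s|\le q^{-3}$ we have
$$
d(V\circ Z_1)=\operatorname{diag}(q^{-1},1,1)\,A_1,\qquad dZ_2=A_2\operatorname{diag}(1,q^{-1},q^{-1}),
$$
with $A_i^{\pm1}$ absolutely bounded. So there all singular values of $dW$ are comparable to $1/q$. Let $W^\tau$, $0\le\tau\le1$, be a smooth periodic isotopy from the identity to $W$, fixed for $|s|\ge1$.

\emph{Transfer to the sphere.} Take $N$ great circles, and $\eta>0$ such that no point is within $3\eta$ of three of them. For the $i$-th circle use stereographic coordinates $x$ on each of its hemispheres. Let $\tau_i$ be a smooth cut-off, equal to $0$ near the circle and to $1$ outside its $\eta$-neighbourhood. Put $\varepsilon_k=q^{-3k}$ and $S_k=\{|s|\le\varepsilon_k\}$. For $k\ge k_0$ and $i\equiv k \pmod N$ define
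$$
\Theta_k(x,s)=\varepsilon_kW^{\tau_i(x)}(x/\varepsilon_k,s/\varepsilon_k).
$$
This mapping moves points by $O(\varepsilon_k)$, and its derivative is $dW^{\tau_i(x)}+O(\varepsilon_k)$. For $k_0$ large it is a local diffeomorphism of the simply connected space $S^2\times\RR$, equal to the identity outside $S_k$. So it is a diffeomorphism preserving $S_k$. Moreover $\|d^2\Theta_k\|\le K/\varepsilon_k$.

The singular values of $d\Theta_k$ lie in $[K_q^{-1},K_q]$, with $K_q$ depending only on $q$. At a point outside the $\eta$-neighbourhood of the circle which is mapped into $S_{k+1}$, they lie in $[(Aq)^{-1},A/q]$, with $A$ absolute.

\emph{The limit.} Let $\Phi_k=\Theta_k\circ\dots\circ\Theta_{k_0}$. If $\Phi_k(x)\in S_{k+1}$, then $\Phi_j(x)\in S_{j+1}$ for all $j\le k$. For $k_0$ large, this trajectory moves horizontally by less than $\eta$ in total. So the better bounds hold at all but at most two of any $N$ consecutive steps. Since $3(1-\gamma)<1$, we can choose first $q$ and then $N$ so that the derivative of any $l$ consecutive steps has norm at most $Ka^l$, where $a=q^{-3(1-\gamma)}$, and has inverse of norm at most $Kq^{6l/5}$.

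The $\Phi_k$ converge uniformly to a mapping $\Theta$. The inverses converge too. Indeed $\Theta_{k+1}^{-1}$ moves only points of $S_{k+1}$, by $O(\varepsilon_{k+1})$, and $\Phi_k^{-1}$ is $Kq^{6k/5}$-Lipschitz on $S_{k+1}$. Hence $\Theta$ is a homeomorphism.

If $\varepsilon_{k+1}<|s|\le\varepsilon_k$, then $\Theta=\Phi_k$ near the point considered. The last step costs only a constant. This gives the first and third bounds in \eqref{theta}. The chain rule gives the second:
$$
\|d^2\Phi_k\|\le K\sum_{j\le k}a^{k-j}\varepsilon_j^{-1}a^{2j}\le Ka^{2k}\varepsilon_k^{-1}=K\varepsilon_k^{1-2\gamma}.
$$
Finally, on $\Theta^{-1}(S_{k+1})$ all the $d\Phi_j$ with $j\ge k$ have norm at most $Ka^k$, and elsewhere they agree. So they converge uniformly, and $\Theta$ is $C^1$ with zero derivative on $\Theta^{-1}(S^2\times0)$.
\end{proof}

\begin{lem}\label{holder}
Let $Y$ be a finite union of disjoint smooth spheres in the interior of a Euclidean ball $M$. Let $\Theta:M\to M$ be obtained by applying Lemma \ref{key} in disjoint collars of these spheres. Let $H:M\to\RR^3$ be continuous and smooth off $Y$, with
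$$
\|dH\|\le K,\qquad \|d^2H\|\le K/\dist(\cdot,Y).
$$
If $\gamma(1+\alpha)\le1$, then $H\circ\Theta$ is of class $C^{1,\alpha}$.
\end{lem}

\begin{proof}
Put $G=H\circ\Theta$. As $H$ is Lipschitz, $G$ has zero derivative on $\Theta^{-1}(Y)$. By \eqref{theta}, the function $\rho=\dist(\Theta(\cdot),Y)^\gamma$ is Lipschitz, say with constant $\ell$. With $\theta=(1-\gamma)/\gamma\in[\alpha,1)$ we have
$$
\|dG\|\le K\rho^\theta,\qquad \|d^2G\|\le K\rho^{\theta-1}.
$$
Let $\rho(x)\ge\rho(x')$. If $|x-x'|\ge\rho(x)/2\ell$, use the first bound at $x$ and $x'$. Otherwise use the second on the segment $[x,x']$. In both cases $\|dG(x)-dG(x')\|\le K|x-x'|^\theta$.
\end{proof}

\section{Proof of Theorem \ref{THM1}.}\label{S:Pf1}

The first lemma is a case of the Morse--Sard theorem for H\"older classes \cite{Mo}. We include the short proof.

\begin{lem}\label{sard}
If $f:U\to\RR^n$ is $C^{1,1/2}$ and $Z=\{\operatorname{rank}df\le n-3\}$, then $\cH^{n-1}(f(Z))=0$.
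\end{lem}

\begin{proof}
Near a point of rank $r\le n-3$, choose $C^{1,1/2}$ coordinates in the source so that $f(x,z)=(x,g(x,z))$ with $x\in\RR^r$. There the set of rank $r$ is $Z_r=\{d_zg=0\}$.

Suppose $\|d_zg\|\le\eta\delta^{1/2}$ on a small cube $Q$ of side $\delta$. Then $f(Q)$ lies within $K\eta\delta^{3/2}$ of a Lipschitz graph over an $r$-cube of side $\delta$. So it is covered by $K(\eta\delta^{1/2})^{-r}$ balls of radius $K\eta\delta^{3/2}$. The $(n-1)$-th powers of their radii add up to at most
$$
K\eta^{n-1-r}\delta^{(3n-3-r)/2}\le K\eta^{n-1-r}\delta^n .
$$
On any cube meeting $Z_r$ we may take for $\eta$ a fixed constant. So Lebesgue null subsets of $Z_r$ have $\cH^{n-1}$-null images. On small dyadic cubes containing a density point of $Z_r$, every point is within $o(\delta)$ of $Z_r$, so $\eta$ may be taken arbitrarily small. Covering the density points by such cubes, with disjoint interiors, finishes the proof.
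\end{proof}

The second lemma goes back to Titus and Young \cite{TY}.

\begin{lem}\label{degree}
Let $f:U\to\RR^n$ be $C^1$, light and open, with $\det df\ge0$. Let $V$ be a bounded open set with $\overline V\subset U$ and $y\notin f(\partial V)$. Then $V$ contains at most $\deg(f,V,y)$ points of $f^{-1}(y)$. Consequently $f$ is discrete.
\end{lem}

\begin{proof}
Given $k$ such points, take disjoint neighbourhoods of them in $V$. Their images all contain a regular value close to $y$. Counting its preimages gives $k\le\deg(f,V,y)$. Since the fibre is closed and totally disconnected, each of its points lies in such a set $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM1}]
By Lemmas \ref{sard} and \ref{classical}(1), the closed set $Z$ has dimension at most $n-2$. So $U\setminus Z$ is connected.

Near a point of $U\setminus Z$ we can write $f(x,z)=(x,g(x,z))$ with $z\in\RR^2$. Each mapping $g(x,\cdot)$ is light and open, hence discrete by Lemma \ref{classical}(2). Thus $f$ is discrete on $U\setminus Z$. By Lemma \ref{classical}(3) and (1), it is a local homeomorphism on a connected open set containing all points where $\det df\ne0$. Its orientation is constant on this set, so $\det df$ does not change sign. Now apply Lemma \ref{degree}, after a reflection if necessary, and then Lemma \ref{classical}(3).
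\end{proof}

\section{Proof of Theorem \ref{THM2}.}\label{S:Pf2}

It suffices to treat $n=3$, since we can take the product with the identity of $\RR^{n-3}$. Fix $\gamma$ with $2/3<\gamma<1/(1+\alpha)$, and put $L=8\cdot10^5$. A large number $m$ will be fixed below. A constant is \textbf{absolute} if it does not depend on $m$; the constants $K$ may depend on $m$.

\subsection{The model}
Let $I=B(0,m)$. The depth of $y$ is $m-|y|$, and $I_\theta$ denotes the open ball of radius $m-L-\theta$ about $0$. Let $p$ range over a maximal $1$-separated subset of $\partial I$.

For each $p$ take the radial segment below $p$ from depth $1$ to depth $L+3$. Let $\delta_p$ be a smooth convex planar disc having this segment as its axis of symmetry, lying within $1/4$ of it, and with sides parallel to it except very near the ends. These discs are disjoint and lie in $\Int I\setminus I_3$. The inner end of the axis lies on $\partial I_3$.

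For $\theta=0,1$, the \textbf{tongue} $T_p^\theta$ is $B(p,(2+\theta)L)\setminus I_\theta$, with its edge rounded at unit scale. Remove $I_\theta$ from the half $I^+$ of the pillow $\Pi(I)$. Cross-glue what remains, for each $p$, with a separate copy of $T_p^\theta$ along $\delta_p\setminus I_\theta$. Call the result $E$ for $\theta=0$ and $M$ for $\theta=1$. By \S\ref{spread}, both are smooth balls, and $E\subset\Int M$.

Let $\Sigma$ be the fold sphere, and put
$$
Y=\Sigma\cup\partial E,\qquad P=E\setminus\Int I^-,\qquad \Omega=P\setminus Y,\qquad u(x)=d(x,\partial E),
$$
where $d$ is measured in $P$. The following facts are immediate.
\begin{itemize}
\item The number of points in a fibre of $\pi|_P$ is absolutely bounded.
\item We have $u\le4L$ on $P$, and $L-2\le u\le L$ on $\Sigma$. Indeed, a path from $\Sigma$ to $\partial E$ either reaches depth $L$, or runs in a tongue from $\delta_p$ to the outer boundary.
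\item For $t\le10L$, the $t$-neighbourhood of $\pi(Y)$ has volume at most an absolute multiple of $m^2t$.
\item Near $\partial E$, the function $u$ is comparable to the distance to $\partial E$ in any Riemannian metric on $M$.
\end{itemize}
The tongues allow us to lift segments across the fold, at the price of a short detour.

\begin{lem}\label{lift}
If $x\in P$ and $|y-\pi(x)|\le u(x)/10$, there is $x'\in P$ with $\pi(x')=y$ and $d(x,x')\le|y-\pi(x)|+10^{-5}u(x)$.
\end{lem}

\begin{proof}
Lift the segment from $\pi(x)$ to $y$. The lift cannot reach $\partial E$. If it does not meet $\Sigma$, we are done. Otherwise let $z$ be its first point on $\Sigma$; then $(L-2)/1.1\le u(x)\le L/0.9$. Go along $\Sigma$ to a point $p$ with $|p-\pi(z)|\le1$, and then radially to depth $1$. This is a branch point belonging to $T_p^0$. The segment from there to $y$ lifts in that tongue, because $\delta_p$ is convex and $|y-p|<L/2$. The detour adds at most $5$ to the length.
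\end{proof}

\subsection{Sites}
A number $r=jt$, with $t$ an integer power of $2$ and $j$ an integer, $1000\le j<2000$, is called an admissible radius with mesh $t$.

\begin{defn}
A \textbf{site} is a pair $\sigma=(x,r)$, where $r$ is admissible with mesh $t$, $x\in P$ and $\pi(x)\in t\ZZ^3$, such that one of the following holds:
\begin{enumerate}
\item $r\le u(x)/100\le1.01\,r$;
\item $r=4000\cdot2^{-k}$ for an integer $k\ge0$, and $d(x,\Sigma)\le r/100$.
\end{enumerate}
Two sites are \textbf{neighbours} if the ratio of their radii is in $[1/2,2]$ and $d(x,x')\le0.27\min(r,r')$.
\end{defn}

Sites of the first kind accumulate on $\partial E$, and sites of the second kind on $\Sigma$. By the facts above, the number of neighbours of a site is absolutely bounded. The number of sites with radius in $[t,2t)$ is at most an absolute multiple of $m^2/t^2$, and all radii are at most $L/25$.

\begin{lem}\label{sites}
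\begin{enumerate}
\item[(a)] For $x\in P\setminus\partial E$ there is a site $(x',r')$ with $r'\le u(x)/100$ and $d(x,x')\le r'/100$. For $x\in\Sigma$ there is a site of the second kind with $d(x,x')\le r'/100$, for each radius $r'$ of that kind.
\item[(b)] If $(x,r)$ is a site and $0.9\,r\le|y-\pi(x)|\le1.03\,r$, then there is a neighbour $(x',r')$ with $0.44\,r'\le|y-\pi(x')|\le0.8\,r'$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $x\in P\setminus\partial E$, choose an admissible $r'$ with
$$
1.005\le u(x)/(100r')\le1.0061 .
$$
Let $|y_0-\pi(x)|\le0.26\,r'$. Take a lattice point for the mesh of $r'$ within $r'/1000$ of $y_0$, and lift it to $x'$ by Lemma \ref{lift}. Then $d(x,x')\le|y_0-\pi(x)|+0.0021\,r'$. Since $u$ is $1$-Lipschitz, $(x',r')$ is a site of the first kind.

The choice $y_0=\pi(x)$ proves the first part of (a). For the second part, take a lattice point of $\Int I$ within $r'/200$ of $\pi(x)$ and lift the segment to it.

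For a site of the first kind, (b) follows with $y_0=\pi(x)+(y-\pi(x))/4$; here $0.99\le r'/r\le1.01$. For a site of the second kind with $r\le2000$, apply the second part of (a) with $r'=2r$ at a nearest point of $\Sigma$. This gives $d(x,x')\le r/50$, which suffices. For $r=4000$, use $y_0=\pi(x)$; then $7900\le r'\le8000$ and $d(x,x')\le r/50$.
\end{proof}

\subsection{Attaching the pillows}
Let $\nu$ be an absolute integer, fixed in Step 1 below, and assume $m\ge10^7L\nu$. Each site $\sigma=(x,r)$ carries $2\nu$ \textbf{islands} $c=(\sigma,i)$, $1\le i\le2\nu$. They are of the first class if $i\le\nu$ and of the second class otherwise. Put
$$
r_c=r\Bigl(1+\frac{i}{200\nu}\Bigr),\qquad \lambda_c=\frac{r_c}{m},\qquad \tau_c(y)=\pi(x)+\lambda_cy,\qquad I_c=\tau_c(I).
$$

We call a family of graphs, discs, balls or mappings between them, indexed by islands, \textbf{uniform} if two conditions hold.
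\begin{itemize}
\item The member with index $c$ lies within distance $Kr_c$ of its site, and at distance at least $r_c/K$ from $Y$ and from the branch set of $P$.
\item Only finitely many different members remain when $\pi$ is replaced by $\tau_c^{-1}\circ\pi$.
\end{itemize}
We use the same word in manifolds obtained from $\Omega$ by uniform families of cross-gluings.

Members which come close to each other have comparable radii, and their sites lie over comparable lattices. So each member is close to boundedly many others, in finitely many possible relative positions. This has two consequences. First, any choice which depends only on nearby uniform data can be made uniformly; in particular, disjoint members have uniform disjoint neighbourhoods. Second, uniform families of graphs can be put in general position without losing uniformity. To do so, colour the members with finitely many colours so that close members have different colours, and perturb one colour after another.

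\begin{prop}\label{surgery}
There are a spread manifold $X$, a diffeomorphism $h:\Omega\to X$, and embeddings $j_c:M\to X$, one for each island, such that:
\begin{enumerate}
\item $\pi\circ j_c=\tau_c\circ\pi$;
\item the balls $j_c(M)$ are disjoint and contain all the folds of $X$;
\item $\pi\circ h=\pi$ outside a uniform family of compact sets, and the restrictions of $h$ to these sets, as well as the mappings $h^{-1}\circ j_c$, are uniform.
\end{enumerate}
\end{prop}

\begin{proof}
We attach one pillow $\Pi(I_c)$ for each island. Its tongues will be found inside other pillows.

\emph{Step 1: hosts.} For each island $c$ and each $p$, apply Lemma \ref{sites}(b) to $y=\tau_c(p)$ and obtain a neighbouring site $\sigma'=(x',r')$. Put $\omega'=10Lr'/m$. The ball $B(y,\omega')$ contains $\tau_c(T_p^1\cup\delta_p)$. We call it the \textbf{envelope} of $(c,p)$, and $c$ its \textbf{owner}.

Among the envelopes assigned to $\sigma'$, only an absolutely bounded number have centres within $100\omega'$ of a given one. Indeed, they come from boundedly many sites. The spheres $\partial I_c$ of one site are at least $r'/(400\nu)>200\omega'$ apart, so each site contributes at most one owner. For one owner, the centres are $r'/(2m)$-separated. The resulting bound does not depend on $\nu$, and we take $\nu$ larger than it.

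By greedy colouring, we assign to each $(c,p)$ a \textbf{host}: an island of $\sigma'$, of the class opposite to that of $c$, such that envelopes with the same host have centres at least $100\omega'$ apart. They lie in the shell
\begin{equation}\label{shell}
0.4\,r'<|y-\pi(x')|<0.9\,r'.
\end{equation}
Call two islands \textbf{partners} if one hosts an envelope owned by the other. From now on $a$ is of the first class and $b$ of the second.

\emph{Step 2: the first class.} For each island $c$ choose a regular point $z_c\in\Omega$ within distance $r/100$ of its site $(x,r)$. For partners $a,b$, join $z_b$ to $z_a$ by an arc in the regular part of $\Omega$ whose image lies in $B(\pi(x),0.3\,r)$ for both sites. This is possible because the sites are neighbours.

These choices can be made uniform. After normalisation, the neighbourhood of a small site is close to a ball of $\RR^3$, possibly cut by a plane or doubly covered with branching along a line. Such pictures form a compact family, and a choice valid for one picture is valid for nearby ones.

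By general position, the points $z_c$ are distinct and each arc avoids those which are not its ends. Choose a uniform family of small disjoint flat discs $\Delta_a$, centred at the $z_a$, each meeting only the arcs which end at its centre. Cross-glue $\Omega$ with $\Pi(I_a)$ along $\Delta_a$ and the corresponding disc of $I_a^+$. Doing this for all $a$ gives a spread manifold $X_1$. Each arc from $z_b$ towards $z_a$ can now be made to cross $\Delta_a$ and enter $I_a^+$.

\emph{Step 3: trees.} Fix partners $a,b$. For each pair $(c,p)$ whose owner and host are $a$ and $b$, in either order, consider the copy of $\tau_c(\delta_p)$ in $I_a^+$. Call it a \textbf{tip} of $b$. Its inner end lies on the boundary of the open convex set
$$
G=\tau_a(I_3)\cap\tau_b(I_3).
$$
The tongues and discs owned by $a$ or $b$ lie outside $G$. Call \textbf{obstacles} the envelopes hosted by $a$ or $b$ and owned by neither.

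We claim that our arc can be continued inside $I_a^+$, over $G$ and avoiding the obstacles, to the inner end of each of these tips. Let $\omega$ be the larger of the two envelope radii. Obstacles with the same host have centres at least $50\omega$ apart. If two with different hosts have centres within $10\omega$, replace them by the ball of radius $11\omega$ about one of the centres. We obtain finitely many disjoint small balls.

By \eqref{shell}, each of these balls is far from at least one of the two spheres bounding $G$. So the part of its boundary inside $G$ is connected, and the balls do not disconnect $G$. They miss the disc $\pi(\Delta_a)$, by \eqref{shell}. They also miss the tips. Indeed, a tip is separated from the obstacles which have its host by Step 1, and from those hosted by its owner by \eqref{shell}. This proves the claim.

The arcs issuing from $z_b$, for all partners $a$, form a tree joining all the tips of $b$. By general position, the trees are disjoint, consist of regular points, and are mapped injectively by $\pi$. The tips of $b$ have disjoint images. By construction, the image of the tree meets them only at its ends. Thicken the tree to narrow bands attached to the tips. This gives a uniform family of disjoint smooth discs $\Delta_b\subset X_1$, each mapped by $\pi$ diffeomorphically into $\Int I_b$.

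\emph{Step 4: the second class.} Cross-glue $X_1$ with $\Pi(I_b)$ along $\Delta_b$ and the corresponding disc of $I_b^+$, for all $b$. The result is $X$.

For any island $c$, consider the pillow $\Pi(I_c)$ with $\tau_c(I_1)$ removed from $I_c^+$, together with the copies of the tongues $\tau_c(T_p^1)$ in the upper halves of their hosts. By \eqref{shell} and Step 1, all these pieces, for all $c$, are disjoint before gluing. By Step 3, the gluing discs meet them only in the tips. The tip $(c,p)$ cross-glues the pillow of $c$ with its tongue $p$ exactly as in the model. This gives the embeddings $j_c$, with (1) and (2).

Finally, each of the two rounds of gluing is a connected sum with spheres, performed in a uniform family of disjoint balls. Choose the diffeomorphisms $\Omega\to X_1$ and $X_1\to X$ of \S\ref{spread} uniformly, and let $h$ be their composition. This gives (3).
\end{proof}

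\subsection{A self-similar mapping}\label{selfsim}
Put $\mu_c=(4\lambda_c)^{1/(1+\alpha)}$ and $\beta=3/(1+\alpha)$. Since $\beta>2$, the count of sites gives
\begin{equation}\label{volume}
\sum_c\mu_c^3\le A\sum_{t=2^k\le L}\frac{m^2}{t^2}\Bigl(\frac tm\Bigr)^{\beta}\le A'm^{2-\beta},
\end{equation}
with $A,A'$ absolute. We now fix $m$ so large that any finite number of balls with radii $\mu_c$ can be placed disjointly inside $B(0,1/2)$. This is possible by \eqref{volume}: enclose the balls in dyadic cubes and place the cubes in order of decreasing size.

Identify $M$ smoothly with the unit ball of $\RR^3$ so that $B(0,1/2)\subset\Omega$. Let $\Theta:M\to M$ be given by Lemma \ref{key} in thin collars of $\Sigma$ and $\partial E$ which avoid $B(0,1/2)$ and $\partial M$. Define \textbf{cells} $M_c$ and diffeomorphisms $\kappa_c$ by
$$
M_c=\Theta^{-1}h^{-1}(j_c(M)),\qquad \kappa_c=j_c^{-1}\circ h\circ\Theta:M_c\to M .
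$$
The cells are disjoint and locally finite in $\Theta^{-1}(\Omega)$.

On $\Theta(M_c)$ the distance to $Y$ is comparable to $r_c$, and we may use $\pi$ as a local coordinate. In this coordinate, by uniformity, the first two derivatives of $j_c^{-1}\circ h$ are at most $K/r_c$ and $K/r_c^2$, and the inverse of the first is at most $Kr_c$. The first two derivatives of $\pi$ are bounded off $\Sigma$. At distance at least $r_c/K$ from the branch set we have $\|(d\pi)^{-1}\|\le Kr_c^{-1/2}$. Together with \eqref{theta}, this gives
\begin{equation}\label{kappa}
\|d\kappa_c\|\le Kr_c^{-\gamma},\qquad \|d^2\kappa_c\|\le Kr_c^{-2\gamma},\qquad \|d\kappa_c^{-1}\|\le Kr_c^{1/10}.
\end{equation}

Fix a closed ball $M'\subset\Int M$ which contains $E$ and the collars. Let $\mathcal B$ be the Banach space of $C^{1,\alpha}$ mappings $v:M\to\RR^3$ vanishing outside $M'$, normed by the $\alpha$-H\"older seminorm of $dv$. By \eqref{kappa}, on any segment in $M_c$ the derivative of $\lambda_c\,v\circ\kappa_c$ has H\"older seminorm at most
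\begin{equation}\label{small}
Kr_c^{1-\gamma(1+\alpha)}\|v\| .
\end{equation}
The exponent is positive. So, for all but finitely many islands, this is at most $\|v\|/4$, the mapping $\kappa_c^{-1}$ is $\frac12$-Lipschitz, and $M_c$ misses $B(0,1/2)$. Call these islands small and the others large.

The complement of the small cells in $\Theta^{-1}(\Omega)$ is a connected open set. It contains $B(0,1/2)$ and the large cells. By Lemma \ref{classical}(4) and the choice of $m$, we can precompose $\Theta$ with a diffeomorphism compactly supported in this set, so that each large $M_c$ becomes a ball of radius $\mu_c$ and $\kappa_c$ a similarity. We allow similarities of either orientation. The small cells are unaffected, and Lemma \ref{holder} still applies. Since $\lambda_c\mu_c^{-1-\alpha}=1/4$, the bound $\|v\|/4$ now holds for every island, and every $\kappa_c^{-1}$ is $\frac12$-Lipschitz.

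Define
$$
Tv=\sum_c\lambda_c\,v\circ\kappa_c ,
$$
each term being extended by zero. The terms have disjoint supports and tend to zero in $C^1$. If a segment leaves a cell, the derivative of the corresponding term vanishes at the exit point. Hence $T$ maps $\mathcal B$ into itself and $\|T\|\le1/2$.

Choose a smooth mapping $\tilde\pi:M\to\RR^3$ equal to $\pi$ outside $E$. Define $H:M\to\RR^3$ to be
\begin{itemize}
\item $\tau_c\circ\tilde\pi\circ j_c^{-1}\circ h$ on $h^{-1}(j_c(M))$;
\item $\pi\circ h$ on the rest of $\Omega$;
\item $\pi$ outside $\Omega$.
\end{itemize}
By Proposition \ref{surgery}, $H$ is smooth off $Y$. It satisfies $|H-\pi|\le K\dist(\cdot,Y)$ and the hypotheses of Lemma \ref{holder}. So $H\circ\Theta-\tilde\pi\in\mathcal B$. Let $v\in\mathcal B$ solve
$$
v=H\circ\Theta-\tilde\pi+Tv,
$$
and put $F=\tilde\pi+v$. Then $F$ is of class $C^{1,\alpha}$, equals $\pi$ near $\partial M$, and satisfies
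\begin{equation}\label{F}
F=\begin{cases}
\tau_c\circ F\circ\kappa_c&\text{on }M_c,\\
\pi\circ h\circ\Theta&\text{on the rest of }\Theta^{-1}(\Omega),\\
\pi\circ\Theta&\text{outside }\Theta^{-1}(\Omega).
\end{cases}
\end{equation}

\begin{prop}\label{top}
On $\Int M$, the mapping $F$ is open and light, but not discrete.
\end{prop}

\begin{proof}
Since $F(\Theta^{-1}(I^-))=I$, we have $F(M_c)\supset I_c$. Let $R=\max|F|$. Outside the cells $|F|\le m+3L$, and on a cell $|F|\le m+2L+RL/(20m)$. Hence $R\le m+3L\le1.01\,m$. So, if $c$ belongs to the site $(x,r)$, then
$$
F(M_c)\subset B(\pi(x),1.03\,r).
$$
By Lemma \ref{sites}(b), each point of this ball is interior to $I_c$ or to the ball $I_{c'}$ of an island of a neighbour. Thus
\begin{equation}\label{inside}
F(M_c)\subset\Int F(M).
\end{equation}
The cells of generation $k$ are the sets $\kappa_{c_1}^{-1}\cdots\kappa_{c_k}^{-1}(M)$. Their diameters are at most $2^{1-k}$.

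\emph{Openness.} Suppose $x$ is interior to cells of all generations. By \eqref{inside} and self-similarity, $F(x)$ is interior to the image of each of these cells. So $F$ is open at $x$.

Otherwise, by self-similarity, we may assume that $x$ is interior to no $M_c$. There are three cases.

If $\Theta(x)\notin Y$, then near $x$ the mapping $F$ is a homeomorphism followed by $\pi$, at a point which is not a fold. This includes the case $x\in\partial M_c$, because $F=\pi$ near $\partial M$. So $F$ is open and discrete near $x$.

If $\Theta(x)\in\Sigma$, Lemma \ref{sites}(a) gives infinitely many islands $c$ with $F(x)\in\Int I_c$, whose cells converge to $x$. Hence $F$ is open at $x$. Each of these disjoint cells also contains a preimage of $F(x)$, so this fibre is not discrete.

If $\Theta(x)\in\partial E$, then $\pi\circ\Theta$ is open at $x$. Let $w$ be near $x$. If $\Theta(w)\notin\Omega$, then $F(w)=\pi(\Theta(w))$. Otherwise Lemma \ref{sites}(a) gives an island $c$ with $\pi(\Theta(w))\in I_c\subset F(M_c)$, and $M_c$ tends to $x$ as $w\to x$. So the image under $F$ of any neighbourhood of $x$ contains the image under $\pi\circ\Theta$ of a smaller one.

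\emph{Lightness.} Let $\Gamma$ be a continuum in a fibre, with more than one point. It avoids the points near which $F$ is discrete. In particular it avoids the boundaries of the cells. It is not contained in $\Theta^{-1}(Y)$, where $F=\pi\circ\Theta$ is finite-to-one. Therefore it meets the interior of a cell, and is contained in it. Repeating the argument, $\Gamma$ lies in cells of all generations, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
Replace $E=P$ by the unit ball of $\RR^3$, with $\pi$ the identity and $\Sigma$ empty, so that all sites are of the first kind. Keep the same $m$, $\nu$ and model $M$; we may assume that the absolute bound on the number of neighbours covers this case too. The parts of Lemma \ref{sites} about sites of the first kind, and Proposition \ref{surgery}, hold with the same proofs.

Apply Lemma \ref{key} to the unit sphere inside $B(0,2)$, and define $H$, the cells and the $\kappa_c$ as in \S\ref{selfsim}. With the mapping $v$ already constructed, put
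$$
f=H\circ\Theta+\sum_c\lambda_c\,v\circ\kappa_c .
$$
No contraction is needed now. Lemma \ref{holder} and \eqref{small} show that $f$ is $C^{1,\alpha}$. It is the identity outside $B(0,2)$, and it maps this ball into itself.

On each cell $f=\tau_c\circ F\circ\kappa_c$. So $f$ is open there, and it is not discrete. The first and third cases in the proof of Proposition \ref{top} show that $f$ is open at the remaining points. The last paragraph of that proof shows that it is light. By Lemma \ref{degree}, its Jacobian takes both signs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
For $\alpha<1/2$, restrict the mapping of Theorem \ref{THM2} to a slightly larger ball and rescale. For $\alpha\ge1/2$, the mapping has degree $\pm1$ over $\Int B$. By Theorem \ref{THM1} and Lemma \ref{degree}, each interior point has exactly one preimage.
\end{proof}

\section{Remark on the exponent.}\label{S:Rem}

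The two proofs rest on the same count. By Sto\"{\i}low's theorem, the orientation can change only on a set where the derivative has corank at least $3$. This set must separate, so for $n=3$ its image has dimension at least $2$. A $C^{1,\alpha}$ mapping of $\RR^3$ sends the zeros of its derivative onto a set of dimension at most $3/(1+\alpha)$. The inequality $3/(1+\alpha)>2$, which excludes the argument of Lemma \ref{sard}, is exactly what makes \eqref{volume} small and allows the choice of $\gamma$.

For $n>3$ our examples are products, so they are not the identity outside a ball. For this reason Corollary \ref{COR} is stated only in dimension $3$. Its positive half holds in all dimensions, with the same proof.

\end{document}
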